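\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\N}{\mathcal N}
\newcommand{\U}{\math\cal U}
\renewcommand{\U}{\mathcal U}
\newcommand{\Am}{\mathsf A}
\newcommand{\Bm}{\mathsf B}
\newcommand{\scp}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\clip}{clip}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Bourgain's Discretization Modulus for Hilbert Space:\\ A Sharp Rate from Dithering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A sufficiently fine net in the unit ball of an $n$-dimensional normed space is almost as hard to embed into a given Banach space as the whole normed space. Bourgain's discretization modulus measures how fine the net must be. Giladi, Naor and Schechtman placed its worst-case value for the target $L_2$ between $n^{-5/2}$ and $n^{-1}$, and asked for its true order, both for $L_2$ and for $L_1$.

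This work settles the question for $L_2$: the order is $n^{-3/2}$, with no logarithmic factor. Both halves of the proof rely on uniform dithering. Steps of dithered length show that finer nets retain the Euclidean distortion of every space, while a dithered scalar quantizer, combined with a thresholding map, embeds coarser nets of an explicit space far better than any linear map embeds the space. For $L_1$ we narrow the range to $[n^{-2},n^{-1}]$, and we show that $1$ is the correct exponent if a factor $O(\log n)$ may be lost in the distortion.
\end{abstract}

\section{Introduction}

Ribe's theorem~\cite{Ribe} asserts that the finite-dimensional linear structure of a Banach space is determined by its metric. Bourgain~\cite{Bou} gave this principle a quantitative form, which turns obstructions to linear embeddings into obstructions to embeddings of finite metric spaces. It has been applied in this way to transportation metrics~\cite{NS,GO}; see~\cite{Naor} for a survey.

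Specifically, let $c_Y(\mathcal S)$ be the least bi-Lipschitz distortion of a metric space $\mathcal S$ in a Banach space $Y$, and write $c_p:=c_{L_p}$. A \emph{$\delta$-net} of a finite-dimensional normed space $X$ is a maximal $\delta$-separated subset of its unit ball $B_X$. For $0<\epsilon<1$, the \emph{discretization modulus} $\delta_{X\hookrightarrow Y}(\epsilon)$ is the supremum of those $\delta\in(0,1)$ for which every $\delta$-net $\N$ satisfies
\[
c_Y(\N)\geq(1-\epsilon)\,c_Y(X).
\]
Its worst value in dimension $n$ is
\[
\delta_n(Y,\epsilon):=\inf\{\delta_{X\hookrightarrow Y}(\epsilon):\dim X=n\},\qquad \delta_n(Y):=\delta_n(Y,1/2).
\]

\paragraph{Discretization for classical targets:}
Giladi, Naor and Schechtman~\cite[Sec.~1]{GNS} proved that $\delta_n(L_p)\gtrsim n^{-5/2}$ for $1\leq p<\infty$, and observed that $\delta_n(L_2)\lesssim n^{-1}$. They asked explicitly for the asymptotic behavior of $\delta_n(L_2)$ and of $\delta_n(L_1)$. To our knowledge, their bounds have not been improved.

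Our main result answers the first question (see Sec.~\ref{sec:rates} for precise statements):
\begin{equation}\label{eq:main}
\delta_n(L_2)\asymp n^{-3/2}.
\end{equation}
Thus neither of the known exponents is the right one. The same rate holds for each fixed $\epsilon\in(0,1)$.

For the second question our answer is partial. We prove that $n^{-2}\lesssim\delta_n(L_1)\lesssim n^{-1}$. We also show that $c_1(X)\lesssim\log(2n)\,c_1(\N)$ as soon as $\delta\leq1/(400n)$, whereas the ratio $c_1(X)/c_1(\N)$ can be a positive power of $n$ when $\delta=n^{-\alpha}$ with $\alpha<1$.

\paragraph{Dithering and non-linear embeddings:}
Our starting point comes from quantized compressive sensing. Let $\Q_w(t):=w\lfloor t/w\rfloor$, applied componentwise to vectors. Xu and Jacques~\cite{XJ} base their analysis on the classical fact that a uniform dither makes this quantizer linear on average:
\begin{equation}\label{eq:unbiased}
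\E\,\Q_w(t+\xi)=t\qquad\text{for }\xi\sim\U([0,w])\text{ and all }t\in\R.
\end{equation}
We keep the dither as a variable, so that $\Am(x):=\Q_w(x+\xi)$, with $\xi\sim\U([0,w]^n)$, is a point in a Hilbert space of random vectors. The increments of $\Am$ are unbiased and lie in $w\mathbb Z^n$. These two facts lead to
\[
\E\|\Am(x)-\Am(x')\|_2^2\ \asymp\ \|x-x'\|_2^2+w\|x-x'\|_1 .
\]
So $\Am$ behaves like the identity on increments with a few large coordinates, and it magnifies increments with many tiny ones. No linear map can do both.

For a space resembling $\ell_1^n$ and $w\asymp\delta$, this gain lasts up to distances of order $\delta n$. We construct such a space in which a second map, exploiting the boundedness of $B_X$, gives the same gain at all distances above order $n^{-1/2}$. The two ranges meet when $\delta\gtrsim n^{-3/2}$, which yields the upper bound in~\eqref{eq:main}.

\paragraph{Utility of dithered steps:}
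For the converse we must rule out such gains for every space and every embedding. We localize the embedding with a window and decompose it into waves $e^{i\scp{\omega}{z}}$. A step $\tau u$ detects such a wave through $1-\cos(\tau\scp{\omega}{u})$, and it misses the wave whenever it matches a period. Replacing $\tau$ by a dither $t\sim\U([-\tau,\tau])$ removes these blind spots, since
\[
\E\big[1-\cos(t\scp{\omega}{u})\big]\ \asymp\ \min(\tau^2\scp{\omega}{u}^2,1).
\]
Short dithered steps then control all frequencies, and hence also the long steps. With $c=c_2(X)\leq\sqrt n$, the window has width of order $1/(c\sqrt n)$, and the short steps must be $\sqrt n$ times smaller. The net resolves them when $\delta\lesssim1/(cn)$.

\paragraph{Paper organization:}
Sec.~\ref{sec:related} reviews earlier work and the tools we borrow. Sec.~\ref{sec:prelim} introduces the dithering estimates, the dual description of distortion and the localization. Secs.~\ref{sec:L2} and~\ref{sec:L1} bound from below the distortion of fine nets in $L_2$ and $L_1$. Sec.~\ref{sec:examples} constructs embeddings of coarser nets, and Sec.~\ref{sec:rates} derives the resulting rates. Two auxiliary lemmas are proved in the appendices.

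\paragraph{Conventions and notations:}
All spaces are real and $L_p:=L_p([0,1])$. The symbols $\lesssim$, $\gtrsim$ and $\asymp$ hide universal constants. We write $\U(\mathcal S)$ for the uniform law on $\mathcal S$, $t_+:=\max(t,0)$, $\sinc t:=\sin(t)/t$, and $\Delta_ah:=h(\cdot+a)-h$. The restriction of a vector $v$ to an index set $I$ is $v_I$. The map $\clip_\lambda$ truncates each coordinate to $[-\lambda,\lambda]$, and $S_\lambda(v):=v-\clip_\lambda(v)$ is soft thresholding. Both are $1$-Lipschitz in each coordinate.

\section{Related works}\label{sec:related}

Table~\ref{tab} compares our bounds with the earlier ones.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|}
\hline
Quantity & Earlier & This work\\ \hline
$\delta_{X\hookrightarrow L_2}(1/2)$, lower bound & $1/(n^2c_2(X))$ \cite{GNS} & $1/(n\,c_2(X))$\\
$\delta_n(L_2)$, lower bound & $n^{-5/2}$ \cite{GNS} & $n^{-3/2}$\\
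$\delta_n(L_2)$, upper bound & $n^{-1}$ \cite{GNS} & $n^{-3/2}$\\
$\delta_n(L_1)$, lower bound & $n^{-5/2}$ \cite{GNS} & $n^{-2}$\\
$\delta_n(L_1)$, upper bound & $n^{-1/2}$ (elementary) & $n^{-1}$\\ \hline
\end{tabular}
\caption{Bounds up to universal constants. The elementary one compares $c_1(\ell_\infty^n)\asymp\sqrt n$ with the distortion $2/\delta$ obtained by sending a $\delta$-net to an equilateral set.}\label{tab}
\end{table}

\paragraph{Discretization by differentiation:}
For arbitrary targets, Bourgain's argument gives $\delta_{X\hookrightarrow Y}(\epsilon)\geq\exp(-(n/\epsilon)^{Cn})$~\cite{Bou,GNS}. Other proofs for uniformly convex targets appear in~\cite{LN,HN}. The closest work to ours is the polynomial bound of~\cite{GNS}, whose scope is studied in~\cite{OR}. It smooths the embedding as in Begun~\cite{Beg}, and then uses its derivatives at all points at once, following Johnson, Maurey and Schechtman~\cite{JMS}. Our Lemma~\ref{lem:smooth} is an averaged form of this smoothing, while our argument for $L_2$ does not differentiate the embedding.

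The upper bound of~\cite{GNS} uses the Hilbertian metric $\|x-x'\|_1^{1/2}$ on $\ell_1^n$. The map $\Am$ realizes the same metric at short distances. Our additional factor $n^{-1/2}$ comes from a different norm, for which a second map handles the long distances.

\paragraph{Kernels and duality:}
Passing from a non-linear embedding to a positive definite function, and then to its spectral measure, goes back to Aharoni, Maurey and Mityagin~\cite{AMM}. Andoni, Krauthgamer and Razenshteyn~\cite{AKR} made this quantitative for maps defined on the whole space, with a logarithmic loss when the final target is $\ell_1$. Proposition~\ref{prop:log} follows that route for a map known only on a net of the ball. Our dual description of distortion is in the tradition of Lindenstrauss and Pe\l czy\'nski~\cite{LP}, and it is normalized by Lewis' change of density~\cite{Lewis}.

\paragraph{Dithered quantization and sparse recovery:}
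Besides~\cite{XJ}, the two regimes of the squared distance between dithered quantized projections were described by Jacques~\cite{Jac}. The collision probability of a randomly shifted grid was used as a kernel by Rahimi and Recht~\cite{RR}. Our example for $L_1$ uses two familiar properties of random sign matrices: a Kashin-type norm equivalence~\cite{Kas}, and the incoherence that separates sparse signals from sparse corruptions~\cite{LDB}.

\section{Preliminaries}\label{sec:prelim}

We use the following standard facts. For finite-dimensional $X$, the distortion $c_Y(X)$ equals the least distortion of a \emph{linear} embedding~\cite{HM}; see also~\cite[Sec.~1]{GNS}. John's theorem gives $c_2(X)\leq\sqrt{\dim X}$. Finally, $L_2$ embeds isometrically into $L_1$, and a finite subset of $L_1$ is isometric to a subset of some $\ell_1^m$~\cite{DL}.

\subsection{Uniform dithering}

\begin{lemma}\label{lem:dither}
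Let $v,v'\in\R^m$, $a:=v-v'$, $\xi\sim\U([0,w]^m)$ and $Z:=\Q_w(v+\xi)-\Q_w(v'+\xi)$. Then
\begin{gather}
\max(\|a\|_2^2,\,w\|a\|_1)\ \leq\ \E\|Z\|_2^2\ \leq\ \|a\|_2^2+w\|a\|_1,\label{eq:moment}\\
1-\|a\|_1/w\ \leq\ \PP[Z=0]\ \leq\ \exp(-\|a\|_1/w).\label{eq:collision}
\end{gather}
Moreover, the characteristic function $\sinc$ of $\U([-1,1])$ satisfies
\begin{equation}\label{eq:sinc}
1-|\sinc s|\ \geq\ \frac{s^2}{6+2s^2}\ \geq\ \frac18\min(s^2,1),\qquad s\in\R.
\end{equation}
\end{lemma}

The proof is in App.~\ref{app:dither}.

\subsection{Witnesses of distortion}

Until the end of Sec.~\ref{sec:L1}, $X$ has dimension $n$, $p\in\{1,2\}$, and
\[
c:=c_p(X),\qquad W:=\begin{cases}c\sqrt n&\text{if }p=2,\\ n&\text{if }p=1.\end{cases}
\]
The next lemma supplies the directions $u$ of the short steps and $y$ of the long steps.

\begin{lemma}\label{lem:witness}
There are a subspace $E\subset X$ of dimension $d\geq1$, a scalar product on $E$ with norm $\|\cdot\|_2$, and random vectors $u,y\in E$ such that $\|u\|_2=\|y\|_X=1$, $\E\|u\|_X^p=1$, and
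\begin{equation}\label{eq:witness}
\E\scp{\omega}{u}^2=\frac{\|\omega\|_2^2}{d},\qquad c^p\,\E|\scp{\omega}{y}|^p\leq\E|\scp{\omega}{u}|^p,\qquad\forall\omega\in E.
\end{equation}
Moreover, a standard Gaussian vector $g$ of $E$ satisfies $\E\|g\|_X\leq W$.
\end{lemma}

\begin{proof}
For a probability measure $\mu$ on the unit sphere of $X^*$, the evaluation map $X\to L_p(\mu)$ is either non-injective or has distortion at least $c$. In both cases
\[
\min_{\|x\|_X=\|y\|_X=1}\int\big(c^p|\omega(y)|^p-|\omega(x)|^p\big)\,d\mu(\omega)\leq0.
\]
By the minimax theorem for continuous functions on compact spaces, there are random unit vectors $x,y$ of $X$ with $c^p\,\E|\omega(y)|^p\leq\E|\omega(x)|^p$ for all $\omega\in X^*$. Let $E$ be the span of the support of $x$. Taking $\omega$ vanishing on $E$ shows that $y\in E$ almost surely.

Lewis' theorem~\cite{Lewis} states that a $d$-dimensional subspace of an $L_p$ space has a basis $(f_i)$ with $\int(\sum_kf_k^2)^{(p-2)/2}f_if_j=1/d$ if $i=j$, and $0$ otherwise. Apply it to $\{\omega(x):\omega\in E^*\}$, and take the resulting functionals as Euclidean coordinates on $E$. Then $\E\|x\|_2^{p-2}\scp{\omega}{x}^2=\|\omega\|_2^2/d$, and so $\E\|x\|_2^p=1$. Let $u$ have the law of $x/\|x\|_2$ after reweighting by the density $\|x\|_2^p$. This gives $\E\|u\|_X^p=1$, the first identity in~\eqref{eq:witness}, and $\E|\scp{\omega}{u}|^p=\E|\scp{\omega}{x}|^p$.

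If $p=1$, the identity $g=d\,\E_u[\scp{g}{u}u]$ yields $\E\|g\|_X\leq d\,\E\|u\|_X\leq n$. If $p=2$, choose a linear map $T$ into a Hilbert space with $\|Ta\|\leq\|a\|_X\leq c\|Ta\|$. Then $\E\|g\|_X^2\leq c^2\E\|Tg\|^2=c^2d\,\E\|Tu\|^2\leq c^2n$.
\end{proof}

\subsection{Localization of an embedding}

\begin{lemma}\label{lem:window}
There is a function $\phi\geq0$ on $E$, supported in $B_X\cap E$, with $\|\phi\|_{L_2(E)}=1$ and
\begin{equation}\label{eq:window}
\|\Delta_a\phi\|_{L_2(E)}\leq2W\|a\|_2+2\|a\|_X,\qquad\forall a\in E.
\end{equation}
\end{lemma}

\begin{proof}
Let $G$ be the density of $g/(2W)$ and set $\phi_0(z):=\sqrt{G(z)}\,(1-\|z\|_X)_+$. By Jensen's inequality, $\|\phi_0\|_{L_2}\geq1-\E\|g\|_X/(2W)\geq1/2$. Also,
\[
\|\Delta_a\sqrt G\|_{L_2}^2=2\big(1-e^{-W^2\|a\|_2^2/2}\big)\leq W^2\|a\|_2^2.
\]
The second factor of $\phi_0$ is bounded by $1$ and is $1$-Lipschitz on $X$. Hence $\|\Delta_a\phi_0\|_{L_2}\leq W\|a\|_2+\|a\|_X$, and we take $\phi:=\phi_0/\|\phi_0\|_{L_2}$.
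\end{proof}

Let $\N$ be a $\delta$-net of $X$ and let $D>c_p(\N)$. Take a $1$-Lipschitz embedding of $\N$ whose inverse is $D$-Lipschitz, and precompose it with a measurable nearest point map. We obtain $f:B_X\to L_p$, with finite range, such that
\begin{equation}\label{eq:f}
\frac{(\|a\|_X-2\delta)_+}{D}\leq\|f(z+a)-f(z)\|_{L_p}\leq\|a\|_X+2\delta,\qquad z,z+a\in B_X.
\end{equation}
We convert $f$ into a function on all of $E$ by the following device.

\begin{lemma}\label{lem:kernel}
Let $\Psi$ be a measurable map with finite range from $B_X$ to the unit sphere of a Hilbert space. Put $k(z,z'):=\scp{\Psi(z)}{\Psi(z')}$ and
\[
K(a):=\int_E\phi(z)\phi(z+a)\,k(z,z+a)\,dz .
\]
There is a random vector $\omega\in E$ with $K(a)=\E\cos\scp{\omega}{a}$ for all $a\in E$. If $\alpha,\alpha'\geq0$ and $1-\alpha\leq k(z,z+a)\leq\alpha'$ whenever $z,z+a\in B_X$, then
\begin{equation}\label{eq:K}
1-K(a)\leq\tfrac12\|\Delta_a\phi\|_{L_2}^2+\alpha,\qquad K(a)\leq\alpha'.
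\end{equation}
\end{lemma}

\begin{proof}
The function $K$ is the autocorrelation of $\phi\Psi$, extended by zero, which has unit $L_2$ norm. By Plancherel's theorem, we can take for $\omega$ a vector with density proportional to $\|\widehat{\phi\Psi}\|^2$. The bounds follow from $\int\phi(z)\phi(z+a)\,dz=1-\frac12\|\Delta_a\phi\|_{L_2}^2\in[0,1]$.
\end{proof}

\section{Distortion of fine nets in $L_2$}\label{sec:L2}

We now compare a long step along $y$ with a short dithered step along $u$.

\begin{proposition}\label{prop:L2}
Given $0<\epsilon<1$, if $\delta\leq(\epsilon/32)^{5/2}/(n\,c_2(X))$, then every $\delta$-net $\N$ of $X$ satisfies $c_2(\N)\geq(1-\epsilon)c_2(X)$.
\end{proposition}

\begin{proof}
Take $p=2$ and set
\[
\eta:=\sqrt{\epsilon/32},\qquad\beta:=\eta/W,\qquad\tau:=\eta^2\beta/\sqrt n,\qquad\ell:=\eta c\beta.
\]
The hypothesis reads $\delta\leq\eta^2\tau$, and it implies $\delta\leq\eta^2\ell$. The Gaussian kernel is positive definite on a Hilbert space, so Lemma~\ref{lem:kernel} applies to
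\[
k(z,z'):=\exp\big(-\|f(z)-f(z')\|_{L_2}^2/(2\beta^2)\big).
\]
We take its vector $\omega$ independent of $(u,y)$. From~\eqref{eq:window}, \eqref{eq:f} and~\eqref{eq:K},
\begin{align}
2(1-K(a))&\leq4(W\|a\|_2+\|a\|_X)^2+\beta^{-2}(\|a\|_X+2\delta)^2,\label{eq:up}\\
K(a)&\leq\exp\big(-(\|a\|_X-2\delta)_+^2/(2\beta^2D^2)\big).\label{eq:low}
\end{align}

\emph{Short steps.} Let $t\sim\U([-\tau,\tau])$ be an independent dither. Since $\E t^2=\tau^2/3$, $\E\|u\|_X^2=1$ and $W\geq1$, Minkowski's inequality and~\eqref{eq:up} give
\[
2\,\E(1-K(tu))\leq\frac{\tau^2}{3}\Big(16W^2+\frac{(1+4\delta/\tau)^2}{\beta^2}\Big)\leq\frac{\tau^2}{3\beta^2}(1+24\eta^2+16\eta^4).
\]
Define the increasing function $\psi(r):=r^2/(1+\tau^2r^2/3)$ on $[0,\infty)$. By~\eqref{eq:sinc}, the bound $|\scp{\omega}{u}|\leq\|\omega\|_2$ and~\eqref{eq:witness},
\[
2\,\E(1-K(tu))=2\,\E\big(1-\sinc(\tau\scp{\omega}{u})\big)\geq\E\frac{\tau^2\scp{\omega}{u}^2}{3+\tau^2\|\omega\|_2^2}=\frac{\tau^2}{3d}\,\E\psi(\|\omega\|_2).
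\]
Therefore
\begin{equation}\label{eq:spectrum}
\frac{\beta^2}{d}\,\E\psi(\|\omega\|_2)\leq1+24\eta^2+16\eta^4.
\end{equation}

\emph{Long steps.} Let $R:=2\sqrt d/(\eta\beta)$, so that $\tau^2R^2\leq4\eta^2$. For fixed $\omega$, \eqref{eq:witness} gives
\[
2\,\E_y\big(1-\cos(\ell\scp{\omega}{y})\big)\leq\min\Big(4,\frac{\ell^2\|\omega\|_2^2}{c^2d}\Big)=\frac{\eta^2\beta^2}{d}\min(R,\|\omega\|_2)^2 .
\]
As $\psi$ is increasing, $\min(R,r)^2\leq(1+\tau^2R^2/3)\psi(r)$ for all $r\geq0$. Averaging over $\omega$, and using~\eqref{eq:spectrum} and $\eta^2\leq1/32$, we find
\begin{equation}\label{eq:long}
2\,\E(1-K(\ell y))\leq\eta^2(1+\tfrac43\eta^2)(1+24\eta^2+16\eta^4)\leq\eta^2(1+27\eta^2).
\end{equation}

\emph{Comparison.} Put $s:=(\ell-2\delta)^2/(\beta D)^2\geq\eta^2(1-4\eta^2)(c/D)^2$. By~\eqref{eq:low}, the left side of~\eqref{eq:long} is at least $2(1-e^{-s/2})\geq(1/s+1/2)^{-1}$. Hence $\eta^2/s\geq1-28\eta^2$, and
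\[
(D/c)^2\geq(1-4\eta^2)(1-28\eta^2)\geq1-\epsilon.
\]
Letting $D$ decrease to $c_2(\N)$ completes the proof.
\end{proof}

\section{Distortion of fine nets in $L_1$}\label{sec:L1}

Here $p=1$ and $W=n$, and we may assume that $f$ takes values in $\ell_1^m$. We quantize the embedding itself. For a resolution $\beta>0$ and a dither $\xi\sim\U([0,\beta]^m)$, define
\[
k(z,z'):=\PP\big[\Q_\beta(f(z)+\xi)=\Q_\beta(f(z')+\xi)\big].
\]
By~\eqref{eq:collision} and~\eqref{eq:f},
\begin{equation}\label{eq:k1}
1-\frac{\|a\|_X+2\delta}{\beta}\leq k(z,z+a)\leq\exp\Big(-\frac{\|a\|_X-2\delta}{\beta D}\Big).
\end{equation}

\subsection{Almost lossless discretization}

The comparison of frequencies is now replaced by a smoothing inequality.

\begin{lemma}\label{lem:smooth}
Let $\gamma$ be a standard normal variable independent of $u$. For $h\in L_1(E)$ and $\sigma,\ell>0$,
\[
\E\|\Delta_{\ell y}h\|_{L_1}\leq2\,\E\|\Delta_{\sigma g}h\|_{L_1}+\frac{\ell}{2c\sigma}\,\E\big[|\gamma|\,\|\Delta_{2\sigma\gamma u}h\|_{L_1}\big].
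\]
\end{lemma}

\begin{proof}
The smooth function $h_\sigma(z):=\E h(z+\sigma g)$ satisfies $\|h-h_\sigma\|_{L_1}\leq\E\|\Delta_{\sigma g}h\|_{L_1}$. Applying~\eqref{eq:witness} to its gradient at each point gives
\[
\E\|\Delta_{\ell y}h_\sigma\|_{L_1}\leq\ell\,\E\int|\scp{\nabla h_\sigma}{y}|\leq\frac\ell c\,\E\int|\scp{\nabla h_\sigma}{u}|.
\]
For fixed $u$, write $g=g'+\gamma u$ with $g'\perp u$. Gaussian integration by parts and the symmetry of $\gamma$ yield
\[
\scp{\nabla h_\sigma(z)}{u}=\frac1{2\sigma}\,\E\big[\gamma\big(h(z+\sigma g'+\sigma\gamma u)-h(z+\sigma g'-\sigma\gamma u)\big)\big].
\]
Integrating the absolute value over $z$ and using the triangle inequality proves the claim.
\end{proof}

\begin{proposition}\label{prop:L1}
Given $0<\epsilon<1$, if $\delta\leq(\epsilon/11)^4/n^2$, then every $\delta$-net $\N$ of $X$ satisfies $c_1(\N)\geq(1-\epsilon)c_1(X)$.
\end{proposition}

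\begin{proof}
Set $\eta:=\epsilon/11$, $\beta:=\eta/n$, $\sigma:=\eta^2\beta/n$ and $\ell:=\eta c\beta$. Then $\delta\leq\eta\sigma$ and $2\delta\leq\eta\ell$. For $q\in\beta\mathbb Z^m$, let $h_{\xi,q}(z)$ equal $\phi(z)^2$ if $z\in B_X$ and $\Q_\beta(f(z)+\xi)=q$, and $0$ otherwise. Define
\[
\rho(a):=\frac12\,\E_\xi\sum_q\|\Delta_ah_{\xi,q}\|_{L_1}=1-\int_E\min\big(\phi(z)^2,\phi(z+a)^2\big)\,k(z,z+a)\,dz.
\]
The minimum has integral $1-\frac12\|\Delta_a(\phi^2)\|_{L_1}$, which lies between $1-\|\Delta_a\phi\|_{L_2}$ and $1$ by Cauchy--Schwarz. Hence~\eqref{eq:window} and~\eqref{eq:k1} give
\[
\beta\rho(a)\leq2\eta\|a\|_2+(1+2\eta)\|a\|_X+2\delta,\qquad\rho(\ell y)\geq1-e^{-s},
\]
where $s:=(\ell-2\delta)/(\beta D)\geq\eta(1-\eta)c/D$. Since $\E\|g\|_X\leq n$ and $\E\|u\|_X=1$,
\[
\beta\,\E\rho(\sigma g)\leq(1+6\eta)\sigma n\leq2\eta^2\beta,\qquad\beta\,\E\big[|\gamma|\rho(2\sigma\gamma u)\big]\leq2\sigma(1+5\eta).
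\]
Apply Lemma~\ref{lem:smooth} to each $h_{\xi,q}$, sum over $q$ and average over $\xi$. We obtain
\[
(1/s+1)^{-1}\leq1-e^{-s}\leq4\eta^2+\eta(1+5\eta)=\eta(1+9\eta).
\]
Thus $\eta/s\geq1-10\eta$ and $D/c\geq(1-\eta)(1-10\eta)\geq1-\epsilon$.
\end{proof}

\subsection{Discretization with a logarithmic loss}

A dither with several scales allows a much coarser net.

\begin{proposition}\label{prop:log}
If $\delta\leq1/(400n)$, then every $\delta$-net $\N$ of $X$ satisfies $c_1(X)\lesssim\log(2n)\,c_1(\N)$.
\end{proposition}

\begin{proof}
Take $\beta:=1/n$. Lemma~\ref{lem:kernel} applies to $k$: let $\Psi(z)$ be the random basis vector of $\ell_2(\beta\mathbb Z^m)$ indexed by $\Q_\beta(f(z)+\xi)$. Since $\|\Delta_a\phi\|_{L_2}\leq2$, \eqref{eq:window}, \eqref{eq:K} and~\eqref{eq:k1} give
\[
1-K(a)\leq2n\|a\|_2+3n\|a\|_X+2n\delta.
\]
Let $L:=\lceil\log_2(2n)\rceil$, $\tau:=1/(500n(L+1))$ and
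\[
\zeta:=\sum_{j=0}^L2^{-j}\sum_{i=1}^{2^j}t_{ij}u_{ij},
\]
where the $t_{ij}\sim\U([-\tau,\tau])$ and the copies $u_{ij}$ of $u$ are all independent. Both $\E\|\zeta\|_2$ and $\E\|\zeta\|_X$ are at most $(L+1)\tau/2$. So $\E(1-K(\zeta))\leq1/100$.

For fixed $\omega$, independence and~\eqref{eq:sinc} give $\E_\zeta\cos\scp{\omega}{\zeta}\leq e^{-V(\omega)/8}$, where
\[
V(\omega):=\sum_{j=0}^L2^j\,\E_u\min\big(4^{-j}\tau^2\scp{\omega}{u}^2,1\big).
\]
It follows that $\PP[V(\omega)>1]\leq0.01/(1-e^{-1/8})\leq0.09$.

Suppose that $V(\omega)\leq1$. Then $\tau\|\omega\|_2\leq2^L$, since otherwise the term $j=L$ would be at least $2^L\,\E_u\scp{\omega}{u}^2/\|\omega\|_2^2=2^L/d\geq2$. Every $r\in[0,2^L]$ satisfies $r\leq1+2\sum_{j=0}^L2^j\min(4^{-j}r^2,1)$, as the term $j=\lfloor\log_2r\rfloor$ shows when $r\geq1$. Taking $r=\tau|\scp{\omega}{u}|$ gives $\E_u|\scp{\omega}{u}|\leq3/\tau$. By~\eqref{eq:witness}, $\E_y|\scp{\omega}{y}|\leq3/(c\tau)$.

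Finally, let $\ell:=D/n+2\delta\leq2D/n$. Then $K(\ell y)\leq1/e$ by~\eqref{eq:K} and~\eqref{eq:k1}. Using $1-\cos r\leq\min(2,|r|)$, we get
\[
1-1/e\leq\E(1-K(\ell y))\leq0.18+\frac{3\ell}{c\tau}\leq0.18+3000(L+1)\frac Dc .
\]
Hence $c\leq7000(L+1)D$.
\end{proof}

\section{Embeddings of coarser nets}\label{sec:examples}

We turn to spaces whose nets embed much better than the spaces themselves. In both examples a parameter $M$ measures the gain.

\subsection{A dithered quantized embedding into $L_2$}

Let $H\in\R^{n\times n}$ satisfy $H^\top H=nI$ and $|H_{ij}|\leq\sqrt2$. The Hartley matrix $H_{ij}=\cos(2\pi ij/n)+\sin(2\pi ij/n)$ is an example for every $n$.

\begin{proposition}\label{prop:ex2}
Given $M\geq1$, let $X$ be $\R^n$ with the norm
\[
\|a\|_X:=\max\big(\|a\|_1/M,\ \|Ha\|_\infty\big).
\]
If $6M^7n^{-3/2}\leq\delta<1$, then every $\delta$-net $\N$ of $X$ satisfies $c_2(\N)<7c_2(X)/M$.
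\end{proposition}

\begin{proof}
\emph{Linear maps.} The rows $h_j$ of $H$ and the basis vectors $e_i$ satisfy $\|h_j\|_X\geq n$ and $\|e_i\|_X\leq\sqrt2$. For any linear map $T$ into a Hilbert space, $\sum_j\|Th_j\|^2=n\sum_i\|Te_i\|^2$. Therefore $c_2(X)\geq\sqrt{n/2}$.

\emph{The embedding.} Set $w:=\delta/M$, $\lambda:=4M^3/n$ and $\theta:=4M^4/\sqrt n$. With $\xi\sim\U([0,w]^n)$, define
\[
\Am(x):=\Q_w(x+\xi),\qquad\Bm(x):=\frac M{\sqrt n}\,S_\theta\big(H\clip_\lambda(x)\big).
\]
We view $(\Am,\Bm)$ as a map into the Hilbert direct sum of the square integrable random vectors and $\R^n$. Fix distinct $x,x'\in\N$ and write
\[
a:=x-x',\qquad A:=\big(\E\|\Am(x)-\Am(x')\|_2^2\big)^{1/2},\qquad B:=\|\Bm(x)-\Bm(x')\|_2 .
\]
Let also $b:=\clip_\lambda(x)-\clip_\lambda(x')$, so that $|b_i|\leq|a_i|$ and $|a_i-b_i|\leq|a_i|$ for all $i$.

\emph{Upper bound.} We have $\|a\|_2=\|Ha\|_2/\sqrt n\leq\|a\|_X$ and $w\|a\|_1\leq\delta\|a\|_X\leq\|a\|_X^2$. So~\eqref{eq:moment} gives $A^2\leq2\|a\|_X^2$.

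Since $\|x\|_1\leq M$, we have $\|H\clip_\lambda(x)\|_2^2\leq n\lambda M$. Thus $\Bm(x)$ has at most $n\lambda M/\theta^2$ non-zero entries, and so does $\Bm(x')$. Moreover, $\|Hb\|_\infty\leq\sqrt2\|a\|_1\leq\sqrt2M\|a\|_X$. Consequently,
\[
B\leq\frac M{\sqrt n}\cdot\frac{\sqrt{2n\lambda M}}{\theta}\cdot\sqrt2M\|a\|_X=\|a\|_X .
\]

\emph{Lower bound.} The vector $a-b$ vanishes at each $i$ with $|x_i|,|x_i'|\leq\lambda$, so it has at most $2M/\lambda$ non-zero entries. Hence
\[
\|H(a-b)\|_\infty\leq\sqrt2\,\|a-b\|_1\leq2\sqrt{M/\lambda}\,\|a\|_2=\frac{\sqrt n}M\|a\|_2 .
\]
Since $S_\theta$ moves each coordinate by at most $\theta$, and $A\geq\|a\|_2$ by~\eqref{eq:moment}, this gives
\begin{equation}\label{eq:AB}
A+B\geq\frac M{\sqrt n}\big(\|Ha\|_\infty-2\theta\big).
\end{equation}
We claim that $A+B\geq M\|a\|_X/(2\sqrt n)$. There are three cases.
\begin{itemize}
\item If $\|a\|_X=\|a\|_1/M$, then $A\geq\|a\|_2\geq\|a\|_1/\sqrt n=M\|a\|_X/\sqrt n$.
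\item If $\|a\|_X=\|Ha\|_\infty\geq4\theta$, the claim follows from~\eqref{eq:AB}.
\item If $\|a\|_X=\|Ha\|_\infty<4\theta$, we use the magnification by the quantizer. Here $\|a\|_1\geq\|a\|_X/\sqrt2$, so~\eqref{eq:moment} and the hypothesis on $\delta$ give
\[
A^2\geq w\|a\|_1\geq\frac{\delta\,\|a\|_X^2}{4\sqrt2\,M\theta}=\frac{\delta\sqrt n}{16\sqrt2\,M^5}\|a\|_X^2\geq\frac{M^2}{4n}\|a\|_X^2 .
\]
\end{itemize}
Altogether, $\frac{M^2}{8n}\|a\|_X^2\leq A^2+B^2\leq3\|a\|_X^2$. Therefore $c_2(\N)\leq\sqrt{24n}/M\leq\sqrt{48}\,c_2(X)/M$.
\end{proof}

\subsection{A variant for $L_1$}

The previous space is within a factor $\sqrt2M$ of $\ell_1^n$. To obtain a space far from all subspaces of $L_1$, we replace the basis by a redundant system. The following lemma is proved in App.~\ref{app:matrix}.

\begin{lemma}\label{lem:matrix}
There are universal integers $C_0,M_0\geq1$ such that, for $M\geq M_0$, $n\geq M^3$, $N:=C_0n$ and $s:=\lfloor n/M^3\rfloor$, some $\Phi\in\{\pm1\}^{n\times N}$ satisfies:
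\begin{itemize}
\item[(i)] $\|\Phi^\top\omega\|_1\geq\frac N2\|\omega\|_2$ and $\|\Phi^\top\omega\|_2\leq2\sqrt N\|\omega\|_2$ for all $\omega\in\R^n$;
\item[(ii)] $\|(\Phi z)_I\|_2\leq\|\Phi z\|_2/M$ whenever $|I|\leq s$ and $z$ has at most $s$ non-zero entries.
\end{itemize}
\end{lemma}

\begin{proposition}\label{prop:ex1}
Let $M\geq M_0$ and $\delta_0:=16\sqrt{C_0}\,M^5/n<1$. There is an $n$-dimensional space $X$ such that every $\delta$-net $\N$ of $X$ with $\delta_0\leq\delta<1$ satisfies $c_1(\N)<14c_1(X)/M$.
\end{proposition}

\begin{proof}
As $n\geq M^3$, we can take $\Phi$ from Lemma~\ref{lem:matrix}. Denote its columns by $v_i$, and set
\[
\|a\|_\Phi:=\min\{\|z\|_1:\Phi z=a\},\qquad\|a\|_X:=\max\big(\|a\|_\Phi/M,\ \|a\|_\infty\big).
\]
The dual norm of $\|\cdot\|_\Phi$ is $\|\Phi^\top\omega\|_\infty\geq\|\omega\|_2/2$. Hence $\|a\|_\Phi\leq2\|a\|_2$.

\emph{Linear maps.} A linear map $T:X\to L_1$ has the form $(Ta)(t)=\scp{\omega(t)}{a}$. By (i),
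\[
\frac1n\sum_j\|Te_j\|_{L_1}\leq\frac1{\sqrt n}\int_0^1\|\omega(t)\|_2\,dt\leq\frac2{\sqrt n}\cdot\frac1N\sum_i\|Tv_i\|_{L_1}.
\]
Since $\|e_j\|_X\geq1$ and $\|v_i\|_X=1$, we get $c_1(X)\geq\sqrt n/2$.

\emph{The embedding.} Set $\lambda:=16C_0M^4$ and $\theta:=8\sqrt{C_0}\,M^4/\sqrt n$. Let $P$ be the Euclidean projection onto the polytope $\{r:\|\Phi^\top r\|_\infty\leq\lambda\}$, and define
\[
\Bm(x):=\frac M{\sqrt n}\,S_\theta(P(x)).
\]
Let $x\in B_X$ and $r:=P(x)$. As the polytope contains $0$, we have $\|r\|_2^2\leq\scp{x}{r}\leq M\lambda$. So $\Bm(x)$ has at most $M\lambda/\theta^2=n/(4M^3)\leq s/2$ non-zero entries. Next, $x-r$ lies in the normal cone at $r$, so it is a combination of those $v_i$ with $|\scp{v_i}{r}|=\lambda$. By (i), there are at most $4N\|r\|_2^2/\lambda^2\leq n/(4M^3)\leq s/2$ of them.

Fix distinct $x,x'\in\N$, and put $a:=x-x'$, $b:=P(x)-P(x')$ and $B:=\|\Bm(x)-\Bm(x')\|_2$. Then $a-b=\Phi z$ for some $z$ with at most $s$ non-zero entries. Also $\|a-b\|_2\leq\|a\|_2$, because $x\mapsto x-P(x)$ is non-expansive. By (ii), $\|(a-b)_I\|_2\leq\|a\|_2/M$ for $|I|\leq s$. We apply this to the union of the supports of $\Bm(x)$ and $\Bm(x')$, and then to singletons:
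\[
B\leq\frac M{\sqrt n}\Big(\sqrt s\,\|a\|_\infty+\frac{\|a\|_2}M\Big)\leq2\|a\|_X,\qquad B+\frac{\|a\|_2}{\sqrt n}\geq\frac M{\sqrt n}\big(\|a\|_\infty-2\theta\big).
\]

Map $x\in\N$ to $(x/\sqrt n,\ \Bm(x),\ \delta e_x/\sqrt2)\in\R^n\oplus\R^n\oplus\ell_2(\N)$. The three components have increments of norms $\|a\|_2/\sqrt n$, $B$ and $\delta$. So the map is $\sqrt6$-Lipschitz on $\N$.

Put $\nu:=M\|a\|_X/(2\sqrt n)$. If $\|a\|_X=\|a\|_\Phi/M$, the first increment is at least $\nu$. If $\|a\|_X=\|a\|_\infty\geq4\theta$, the first two add up to at least $\nu$. If $\|a\|_X<4\theta$, the third is $\delta\geq\delta_0=2M\theta/\sqrt n\geq\nu$. In each case the total increment has norm at least $\nu/\sqrt2$. Hence $c_1(\N)\leq c_2(\N)\leq\sqrt{48n}/M<14c_1(X)/M$.
\end{proof}

\section{Decay rate of the discretization modulus}\label{sec:rates}

It remains to combine the preceding propositions.

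\paragraph{A.\hspace{3mm}Hilbert space:}
The two bounds match in the dimension.

\begin{theorem}
For all $n\geq1$ and $0<\epsilon<1$,
\[
\Big(\frac\epsilon{32}\Big)^{5/2}n^{-3/2}\ \leq\ \delta_n(L_2,\epsilon)\ \leq\ 6\Big(\frac7{1-\epsilon}\Big)^7n^{-3/2}.
\]
In particular, $\delta_n(L_2)\asymp n^{-3/2}$.
\end{theorem}

\begin{proof}
The lower bound follows from Prop.~\ref{prop:L2} and $c_2(X)\leq\sqrt n$. For the upper bound, apply Prop.~\ref{prop:ex2} with $M=7/(1-\epsilon)$. It gives one space $X$ with $c_2(\N)<(1-\epsilon)c_2(X)$ for all $\delta$-nets with $6M^7n^{-3/2}\leq\delta<1$.
\end{proof}

\paragraph{B.\hspace{3mm}The space $L_1$:}
Here the exponents match once a logarithmic loss is allowed.

\begin{theorem}
For all $n\geq1$ and $0<\epsilon<1$,
\[
\Big(\frac\epsilon{11}\Big)^4n^{-2}\ \leq\ \delta_n(L_1,\epsilon)\ \lesssim\ (1-\epsilon)^{-5}\,n^{-1}.
\]
Moreover, fix $\alpha>0$ and let $\Gamma_n(\alpha)$ be the supremum of $c_1(X)/c_1(\N)$ over all $n$-dimensional spaces $X$ and all their $n^{-\alpha}$-nets $\N$. For $n$ large enough,
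\[
\Gamma_n(\alpha)\gtrsim n^{(1-\alpha)/5}\quad\text{if }\alpha<1,\qquad\qquad\Gamma_n(\alpha)\lesssim\log n\quad\text{if }\alpha>1.
\]
\end{theorem}

\begin{proof}
The bounds on the modulus follow from Prop.~\ref{prop:L1}, and from Prop.~\ref{prop:ex1} with $M=\max(M_0,14/(1-\epsilon))$; the upper bound is trivial if $\delta_0\geq1$. For $\alpha<1$, use Prop.~\ref{prop:ex1} with $M$ chosen so that $\delta_0=n^{-\alpha}$. For $\alpha>1$, use Prop.~\ref{prop:log}.
\end{proof}

\section{Conclusion and perspectives}

We have shown that nets of mesh of order $n^{-3/2}$ determine the Euclidean distortion of every $n$-dimensional normed space up to a constant factor, and that no larger order suffices. This answers the question of Giladi, Naor and Schechtman for $L_2$. A dithered quantizer provides the gain at short distances in the extremal embedding, and dithered steps show that no embedding of a finer net can gain.

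The order of $\delta_n(L_1)$ itself remains undetermined between $n^{-2}$ and $n^{-1}$. The logarithm in Prop.~\ref{prop:log} counts the scales of the dither, and we do not know whether it can be removed. It would also be interesting to find the order of $\delta_n(L_p)$ for the other values of $p$, and the optimal dependence on $\epsilon$, which we have not tried to obtain.

\appendix

\section{Increments of the dithered quantizer}\label{app:dither}

\begin{proof}[Proof of Lemma~\ref{lem:dither}]
Write $|a_i|=w(j+\vartheta)$ with $j$ an integer and $0\leq\vartheta<1$. Then $|Z_i|\in\{wj,w(j+1)\}$. Since $\Q_w$ is monotone, \eqref{eq:unbiased} (see~\cite[App.~A]{XJ}) gives $\E|Z_i|=|a_i|$. So the larger value has probability $\vartheta$, and
\[
a_i^2\ \leq\ \E Z_i^2=a_i^2+w^2\vartheta(1-\vartheta)\ \leq\ a_i^2+w|a_i| .
\]
Also $Z_i^2\geq w|Z_i|$, whence $\E Z_i^2\geq w|a_i|$. Summing over $i$ proves~\eqref{eq:moment}. By independence, $\PP[Z=0]=\prod_i(1-|a_i|/w)_+$, which implies~\eqref{eq:collision}.

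For $|s|\geq2$, we have $1-|\sinc s|\geq1/2\geq s^2/(6+2s^2)$. For $|s|\leq2$, we have $1-|\sinc s|\geq\frac{s^2}6(1-\frac{s^2}{20})$ and $(1-\frac{s^2}{20})(1+\frac{s^2}3)\geq1$. This proves the first inequality in~\eqref{eq:sinc}. The second follows by treating $s^2\leq1$ and $s^2\geq1$ separately.
\end{proof}

\section{Properties of random sign matrices}\label{app:matrix}

\begin{proof}[Proof of Lemma~\ref{lem:matrix}]
Let $\Phi$ have independent uniform signs as entries. Khintchine's inequality gives $\E\|\Phi^\top\omega\|_1\geq N/\sqrt2$ for unit $\omega$. By symmetrization and the contraction principle~\cite[Thm~4.12]{LT},
\[
\E\sup_{\|\omega\|_2=1}\frac1N\Big|\|\Phi^\top\omega\|_1-\E\|\Phi^\top\omega\|_1\Big|\leq4\sqrt{n/N}.
\]
For $C_0$ large, Markov's inequality shows that the first bound in (i) fails with probability at most $1/4$.

By~\cite[Thm~5.39]{Ver}, the singular values of an $m\times m'$ random sign matrix with $m\geq m'$ lie within $C\sqrt{m'}+t$ of $\sqrt m$, except with probability $2e^{-t^2/C}$, where $C$ is universal. Applied to $\Phi^\top$ with $t=\sqrt N/2$, this shows that the second bound in (i) also fails with probability at most $1/4$ for $C_0$ large.

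Apply the same estimate to all $n\times s$ and $s\times s$ submatrices of $\Phi$, of which there are at most $2(eN/s)^{2s}$. Put $\kappa:=C'\sqrt{s\log(eN/s)}$ with $C'$ a large universal constant. Except with probability $1/4$,
\[
\|\Phi z\|_2\geq(\sqrt n-\kappa)\|z\|_2\qquad\text{and}\qquad\|(\Phi z)_I\|_2\leq\kappa\|z\|_2
\]
for all $z$ and $I$ as in (ii). Since $n/(2M^3)\leq s\leq n/M^3$, we have $\kappa\leq\sqrt n/(2M)$ once $M_0$ is large enough, and (ii) follows. All the properties thus hold together with positive probability.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AMM} I.~Aharoni, B.~Maurey and B.~S.~Mityagin. Uniform embeddings of metric spaces and of Banach spaces into Hilbert spaces. \emph{Israel J. Math.} 52, 1985.

\bibitem{AKR} A.~Andoni, R.~Krauthgamer and I.~Razenshteyn. Sketching and embedding are equivalent for norms. \emph{SIAM J. Comput.} 47, 2018.

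\bibitem{Beg} B.~Begun. A remark on almost extensions of Lipschitz functions. \emph{Israel J. Math.} 109, 1999.

\bibitem{Bou} J.~Bourgain. Remarks on the extension of Lipschitz maps defined on discrete sets and uniform homeomorphisms. In \emph{Geometrical Aspects of Functional Analysis}, Lecture Notes in Math. 1267, 157--167, 1987.

\bibitem{DL} M.~Deza and M.~Laurent. \emph{Geometry of Cuts and Metrics}. Springer, 1997.

\bibitem{GO} C.~Gartland and M.~Ostrovskii. Lower estimates for $L_1$-distortion of transportation cost spaces. arXiv:2602.14852, 2026.

\bibitem{GNS} O.~Giladi, A.~Naor and G.~Schechtman. Bourgain's discretization theorem. \emph{Ann. Fac. Sci. Toulouse Math.} 21(4), 817--837, 2012.

\bibitem{HM} S.~Heinrich and P.~Mankiewicz. Applications of ultrapowers to the uniform and Lipschitz classification of Banach spaces. \emph{Studia Math.} 73, 1982.

\bibitem{HN} T.~Hyt\"onen and A.~Naor. Heat flow and quantitative differentiation. arXiv:1608.01915, 2016.

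\bibitem{Jac} L.~Jacques. A quantized Johnson--Lindenstrauss lemma: the finding of Buffon's needle. \emph{IEEE Trans. Inf. Theory} 61, 2015.

\bibitem{JMS} W.~B.~Johnson, B.~Maurey and G.~Schechtman. Non-linear factorization of linear operators. \emph{Bull. London Math. Soc.} 41, 2009.

\bibitem{Kas} B.~S.~Kashin. Diameters of some finite-dimensional sets and classes of smooth functions. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 41, 1977.

\bibitem{LDB} J.~Laska, M.~Davenport and R.~Baraniuk. Exact signal recovery from sparsely corrupted measurements through the pursuit of justice. \emph{Asilomar Conf. on Signals, Systems and Computers}, 2009.

\bibitem{LT} M.~Ledoux and M.~Talagrand. \emph{Probability in Banach Spaces}. Springer, 1991.

\bibitem{Lewis} D.~R.~Lewis. Finite dimensional subspaces of $L_p$. \emph{Studia Math.} 63, 1978.

\bibitem{LN} S.~Li and A.~Naor. Discretization and affine approximation in high dimensions. \emph{Israel J. Math.} 197, 107--129, 2013.

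\bibitem{LP} J.~Lindenstrauss and A.~Pe\l czy\'nski. Absolutely summing operators in $\mathcal L_p$-spaces and their applications. \emph{Studia Math.} 29, 1968.

\bibitem{Naor} A.~Naor. An introduction to the Ribe program. \emph{Jpn. J. Math.} 7, 2012.

\bibitem{NS} A.~Naor and G.~Schechtman. Planar earthmover is not in $L_1$. \emph{SIAM J. Comput.} 37, 2007.

\bibitem{OR} M.~I.~Ostrovskii and B.~Randrianantoanina. Bourgain discretization using Lebesgue--Bochner spaces. arXiv:1811.04090, 2018.

\bibitem{RR} A.~Rahimi and B.~Recht. Random features for large-scale kernel machines. \emph{Advances in Neural Information Processing Systems} 20, 2007.

\bibitem{Ribe} M.~Ribe. On uniformly homeomorphic normed spaces. \emph{Ark. Mat.} 14, 1976.

\bibitem{Ver} R.~Vershynin. Introduction to the non-asymptotic analysis of random matrices. In \emph{Compressed Sensing: Theory and Applications}, Cambridge Univ. Press, 2012.

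\bibitem{XJ} C.~Xu and L.~Jacques. Quantized compressive sensing with RIP matrices: the benefit of dithering. arXiv:1801.05870, 2018.

\end{thebibliography}

\end{document}
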